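# Modular symbols and central values in prime power level

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a newform of even weight $k$, trivial character and level a power of $3$, $5$ or $7$ satisfies $L(f,k/2)\neq0$ whenever its root number is $+1$. The same holds in level $p^n$, for every odd regular prime $p$, for the forms that are Eisenstein modulo $p$.

**Résumé.** Une forme primitive de poids pair $k$, de caractère trivial et de niveau une puissance de $3$, $5$ ou $7$ vérifie $L(f,k/2)\ne0$ dès que son signe est $+1$. Il en va de même en niveau $p^n$, pour $p$ impair régulier, si la forme est d'Eisenstein modulo $p$.

&nbsp;

This note determines, in certain towers of modular curves, exactly which newforms have a nonzero central value. One expects $L(f,k/2)\ne0$ for almost all newforms of root number $+1$ (see Brumer [4] for $J_0(N)$). Analytic methods give a positive proportion: see Iwaniec and Sarnak [11] and, in level $p^n$, Rouymi [20] and Balkanova and Frolenkov [1]. In level one, Jin [12] recently proved that there is no exception at all, by reducing forms of half-integral weight modulo $2$. His result covers some quadratic twists, including those by $5$ and $-3$; see also [26]. We use a different method to treat every level $p^n$ and every weight.

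Call an eigenform *Eisenstein at $p$* if its Galois representation is reducible modulo some prime above $p$.

**Theorem.** *Let $p$ be an odd regular prime. Let $f$ be a newform of even weight $k\geq2$ on $\Gamma_0(p^n)$, $n\ge0$, which is Eisenstein at $p$. Then $L(f,k/2)\neq0$ if and only if the root number of $f$ is $+1$.*

**Corollary.** *Let $p\in\{3,5,7\}$ and $n\geq 0$. Every newform on $\Gamma_0(p^n)$ with root number $+1$ has a nonzero central value. In particular, the part of $J_0(p^n)^{\rm new}$ on which the Fricke involution acts by $-1$ has finitely many rational points.*

Here is an outline. In the first part we attach to $f$ a vector $\Phi_f$ in a $p$-adic Banach space of modular symbols. The central values of $f$ and of certain quadratic twists are the values on $\Phi_f$ of linear forms $\Lambda_D$. This use of the path $\{0,\infty\}$ is due to Emerton [8]. The $p$-adic Langlands correspondence gives the constituents modulo $p$ of the Hecke eigenspace of $f$.

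In the second part we compute the cohomology of the unit ball $L_f$ of that eigenspace, for a dense subgroup $N$ of the normalizer of the diagonal torus.

**Theorem.** *Under the hypotheses above, $H^1(N,L_f)$ is free of rank one, and $\Lambda_1$ is a basis of its dual.*

So if $L(f,k/2)$ vanished, all these twisted values would vanish. When the root number is $+1$, a theorem of Waldspurger excludes this.

The rank-one statement is an automorphic counterpart of the local sign decomposition of Burungale, Kobayashi, Nakamura and Ota [5], and Colmez and Wang [7] have identified $\{0,\infty\}$ with Kato's class. Neither result is used in the proof. To show that $\Lambda_1$ is nonzero modulo $p$ we compare with an Eisenstein series, following Mazur [16], Stevens [22] and Vatsal [23]. The comparison concerns an auxiliary vector of $L_f$ modulo $p$, and the central value of $f$ itself need not be a unit.

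The appendix contains the classical facts on Siegel units that we need.

**Contents.** 1. Modular symbols of tame level one. 2. Cohomology of the normalizer of the torus. A. Classical computations on Siegel units.

## 1. Modular symbols of tame level one

### 1.1. Symbols and boundary symbols

Throughout, $p$ is odd and $\ell$ denotes a prime different from $p$. Fix embeddings of $\overline{\mathbb Q}$ in $\mathbb C$ and in $\overline{\mathbb Q}_p$; "Eisenstein at $p$" will refer to the latter. Let $E/\mathbb Q_p$ be a sufficiently large finite extension, with ring of integers $\mathcal O$, uniformizer $\varpi$ and residue field $\mathbb F$. Put
$$G=\mathrm{PGL}_2(\mathbb Q_p),\qquad K=\mathrm{PGL}_2(\mathbb Z_p),\qquad \Gamma=\mathrm{PGL}_2(\mathbb Z[1/p]),$$
$$t(a)=\begin{pmatrix}a&0\\0&1\end{pmatrix},\quad u(b)=\begin{pmatrix}1&b\\0&1\end{pmatrix},\quad w=\begin{pmatrix}0&1\\1&0\end{pmatrix},\quad m_{b,d}=\begin{pmatrix}1&b\\0&d\end{pmatrix}.$$
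Let $P$ be the upper triangular subgroup, $T^\circ=t(\mathbb Z_p^\times)$, $U^\circ=u(\mathbb Z_p)$, and $I_1$ the pro-$p$ Iwahori subgroup. A vector is *even* or *odd* if $t(-1)$ multiplies it by $+1$ or $-1$.

Let $\omega:\mathbb Q_p^\times\to\mathbb F_p^\times$ be reduction on units, with $\omega(p)=1$. For a smooth character $\chi:\mathbb Q_p^\times\to\mathbb F^\times$, set
$$I(\chi)=\{\varphi:G\to\mathbb F\text{ locally constant}:\ \varphi(t(a)u(b)g)=\chi(a)\varphi(g)\}.$$
We recall its structure from [2]. If $\chi^2\ne1$, it is irreducible and $\dim I(\chi)^{I_1}=2$. If $\chi^2=1$, it contains $\chi\circ\det$, with irreducible quotient $\mathrm{St}\otimes\chi$. In every constituent, $t(-1)$ acts on the $I_1$-invariants by $\chi(-1)$. We call the constituent even or odd accordingly.

Let $\Delta_0$ be the group of divisors of degree zero on $\mathbb P^1(\mathbb Q)$, and write $\{r,s\}=(s)-(r)$.

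**Definition 1.1.** For $A\in\{E,\mathcal O,\mathbb F\}$, let $\mathcal H(A)$ be the module of maps $\Phi:\Delta_0\times G\to A$, additive in the first variable and continuous in the second, such that $\Phi(\gamma\delta,\gamma g)=\Phi(\delta,g)$ for $\gamma\in\Gamma$.

The group $G$ acts by right translation. This action commutes with the Hecke operators
$$(T_\ell\Phi)(\delta,g)=\Phi(t(\ell)\delta,t(\ell)g)+\sum_{b\bmod\ell}\Phi(m_{b,\ell}\delta,m_{b,\ell}g).$$
We have $G=\Gamma K$, and $\{0,\infty\}$ generates $\Delta_0$ under $\mathrm{PGL}_2(\mathbb Z)$ [15]. So $\Phi$ is determined by the function $\Phi(\{0,\infty\},\cdot)$ on $K$. Consequently $\mathcal H(E)$ is an admissible unitary Banach representation with unit ball $\mathcal H(\mathcal O)$, and $\mathcal H(\mathbb F)$ is smooth and admissible. In the language of [9], $\mathcal H$ is the plus part, with trivial central character, of the compactly supported completed $H^1$ of tame level one.

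Write $C(X)$ for the continuous functions $X\to\mathbb F$, and put $\Gamma_\infty=\Gamma\cap P$. There is an exact sequence, equivariant for $G$ and the $T_\ell$,
$$0\to C(\Gamma\backslash G)\to C(\Gamma_\infty\backslash G)\xrightarrow{\ \partial\ }\mathcal H(\mathbb F)\to\mathcal Y:=H^1(\Gamma,C(G)),\tag{1}$$
where $\partial\varphi(\{\gamma\infty,\gamma'\infty\},g)=\varphi(\gamma'^{-1}g)-\varphi(\gamma^{-1}g)$.

The first term is spanned by the characters $\omega^j\circ\det$ with $j$ even and $\omega^{2j}=1$. The second is induced from $C(\mathbb Z_p^\times/\pm1)$. Its irreducible subquotients are therefore those of the $I(\omega^j)$ with $j$ even.

From now on $j$ is an even class modulo $p-1$. The operator $T_\ell$ acts on $I(\omega^j)$ by
$$\ell^j+\ell^{1-j}.\tag{2}$$
These systems of eigenvalues are pairwise distinct. We write $M_j$ for the generalized eigenspace of (2) in a Hecke module $M$, and we put $\mathcal B_j=\partial I(\omega^j)$. By (1), $\mathcal B_j$ is irreducible: it is the infinite-dimensional constituent of $I(\omega^j)$.

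### 1.2. The vector attached to a newform

Let $\mathcal D$ be the set of positive fundamental discriminants $D$ with $\chi_D(p)=1$, including $D=1$. For $D\in\mathcal D$, define
$$\Lambda_D(\Phi)=\sum_{a\in(\mathbb Z/D\mathbb Z)^\times}\chi_D(a)\,\Phi(m_{a,D}\{0,\infty\},m_{a,D}).$$
In particular $\Lambda_1(\Phi)=\Phi(\{0,\infty\},1)$.

**Lemma 1.2.** *We have $\Lambda_D(t(p)\Phi)=\Lambda_D(\Phi)$ and $\Lambda_D(w\Phi)=-\Lambda_D(\Phi)$.*

*Proof.* The summand is defined for $a\in\mathbb Z[1/p]$ and depends only on $a$ modulo $D$. The first equality follows from $m_{a,D}t(p)=t(p)m_{a/p,D}$. If $aa'+bD=1$, then
$$m_{a,D}\,w=\begin{pmatrix}a&b\\D&-a'\end{pmatrix}m_{a',D}.$$
The second equality follows, since $w\{0,\infty\}=-\{0,\infty\}$ and $\chi_D(a')=\chi_D(a)$. ∎

Let $f=\sum a_mq^m$ be a newform of even weight $k$ on $\Gamma_0(p^n)$. Let $\Pi_f\subset\mathcal H(E)$ be the subspace on which $T_\ell=\ell^{1-k/2}a_\ell$ for all $\ell$. Let $W$ be the space of homogeneous polynomials of degree $k-2$ in two variables over $E$, with the action $(gQ)(v)=\det(g)^{k/2-1}Q(g^{-1}v)$ of $G$. Let $K_0\subset K$ be the subgroup of matrices that are upper triangular modulo $p^n$.

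**Proposition 1.3.** *The space $\mathrm{Hom}_{K_0}(W,\Pi_f)$ is a line. There are a vector $\Phi_f\in\Pi_f$ fixed by $T^\circ$ and a constant $c_f\in\mathbb C^\times$ such that*
$$\Lambda_D(\Phi_f)=c_f\sqrt D\,L(f\otimes\chi_D,k/2)\qquad(D\in\mathcal D),$$
*both sides being algebraic numbers.*

*Proof.* We have $G=\Gamma K_0$, and $\Gamma\cap K_0$ is generated by $\Gamma_0(p^n)$ and $t(-1)$. The formula $\phi(\delta,Q)=\iota(Q)(\delta,1)$ therefore identifies the $K_0$-maps $\iota:W\to\mathcal H(E)$ with the classical modular symbols of weight $k$ for $\Gamma_0(p^n)$ that are fixed by $t(-1)$. Our $T_\ell$ becomes $\ell^{1-k/2}$ times the classical operator.

By Eichler–Shimura and multiplicity one, the eigenspace of $f$ is a line. It is spanned by the symmetrization under $t(-1)$ of
$$(\{r,s\},Q)\mapsto\int_r^sf(z)Q(z,1)\,dz,$$
divided by a period. Take $\Phi_f=\iota(Q_0)$ with $Q_0=(XY)^{k/2-1}$, which is fixed by every $t(a)$.

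Now $m_{a,D}\in K_0$ and $(m_{a,D}Q_0)(z,1)=(z-a/D)^{k/2-1}$. Symmetrization only exchanges $a$ and $-a$, and $\chi_D(-1)=1$. Hence $\Lambda_D(\Phi_f)$ is a fixed nonzero multiple of
$$\int_0^{i\infty}\sum_a\chi_D(a)f(z+a/D)\,z^{k/2-1}dz=\sqrt D\int_0^{i\infty}(f\otimes\chi_D)(z)\,z^{k/2-1}dz.\qquad∎$$

### 1.3. Regular primes and level $p$

From now on $p$ is regular.

**Lemma 1.4.** *Let $g$ be a cuspidal eigenform of weight at least $2$ on some $\Gamma_1(p^r)$, Eisenstein at $p$. Then its $p$-adic representation $\rho_g$ is absolutely irreducible on the decomposition group at $p$. There is no such form in $S_2(\Gamma_1(p))$.*

*Proof.* The two residual characters are unramified outside $p$, so they are trivial over $\mathbb Q(\mu_p)$. Thus the image $H$ of the Galois group of $\mathbb Q(\mu_p)$ is a pro-$p$ group. If inertia at $p$ did not map onto $H$, its image would lie in an open normal subgroup of index $p$. This would give an unramified cyclic extension of $\mathbb Q(\mu_p)$ of degree $p$, contrary to regularity. Since $p$ is totally ramified in $\mathbb Q(\mu_p)$, the local and global images of $\rho_g$ coincide. Globally $\rho_g$ is absolutely irreducible, because $g$ is cuspidal.

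For an eigenform in $S_2(\Gamma_1(p))$, the local representation is either reducible or residually irreducible. Indeed, it is ordinary if the character is trivial, and otherwise this is [21, Theorem 6.11]. Both possibilities are excluded. ∎

**Lemma 1.5.**

1. *We have $\mathcal H(\mathbb F)_j^{I_1}\subset\mathcal B_j$. In particular all its elements are even.*
2. *Suppose $j\ne0$. All elements of $\mathcal Y_j^{I_1}$ are odd. This space has dimension at most $2$, and at most $1$ if $\omega^{2(1-j)}=1$.*

*Proof.* Put $\mathcal Y(I_1)=H^1(\Gamma,C(G/I_1))$, and decompose it according to the characters $\xi$ of $\mathbb F_p^\times$ through which $T^\circ$ acts. By Shapiro's lemma, the $\xi$-part is the subspace of $\mathrm{Hom}(\Gamma_1(p),\mathbb F)$ with nebentypus $\xi^{2}$ on which conjugation by $t(-1)$ acts by $\xi(-1)$. On it, $T_\ell$ is $\xi(\ell)^{-1}$ times the classical operator.

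If $p\ge5$, the parabolic classes in $\mathrm{Hom}(\Gamma_1(p),\mathbb F)$ form $H^1(X_1(p),\mathbb F)$, whose systems of eigenvalues lift to $S_2(\Gamma_1(p))$. If $p=3$ they are zero, since $\Gamma_1(3)$ is generated by unipotent elements. So by Lemma 1.4, $\mathcal Y(I_1)_j$ contains no nonzero parabolic class.

(1) The class in $\mathcal Y(I_1)_j$ of $\Phi\in\mathcal H(\mathbb F)^{I_1}_j$ is parabolic, hence zero. So $\Phi=\partial\varphi$ with $\varphi\in C(\Gamma_\infty\backslash G/I_1)$. As $G=PI_1\sqcup PwI_1$, this last space is the sum of the $I(\omega^i)^{I_1}$ with $i$ even. It remains to take the $j$-component.

(2) Here $p\geq5$. The quotient of $\mathrm{Hom}(\Gamma_1(p),\mathbb F)$ by the parabolic classes is given by the residues at the cusps. The map $z\mapsto-\bar z$ fixes every cusp of $X_1(p)$ and changes the sign of residues. So only odd $\xi$ contribute.

An odd $\xi$ with $\xi^2\neq1$ contributes two Eisenstein classes, with eigenvalues $\xi(\ell)^{\pm1}+\ell\,\xi(\ell)^{\mp1}$. An odd $\xi$ with $\xi^2=1$ contributes one. Comparison with (2) forces $\xi^{\pm1}=\omega^{1-j}$. This proves both assertions for $\mathcal Y(I_1)_j$.

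Put $\mathcal C=C(\Gamma\backslash G)_j$. The Hochschild–Serre sequence [9] gives
$$0\to H^1(I_1,\mathcal C)\to\mathcal Y(I_1)_j\to\mathcal Y_j^{I_1}\to H^2(I_1,\mathcal C).$$
The module $\mathcal C$ is either zero or a line fixed by $I_1$ and $t(-1)$. The space $H^1(I_1,\mathbb F)$ is spanned by two odd characters, given by the off-diagonal entries. For $p\ge5$, $I_1$ is a Poincaré group of dimension $3$, and $t(-1)$ acts trivially on $H^3(I_1,\mathbb F)$. So $H^2(I_1,\mathcal C)$ is odd and has the same dimension as $H^1(I_1,\mathcal C)$. Both assertions thus pass to $\mathcal Y_j^{I_1}$. ∎

### 1.4. Reduction of the eigenspace

We use the following results on the $p$-adic Langlands correspondence.

**Theorem 1.6.**

1. (Pan [17, §6.3].) *Consider a system of Hecke eigenvalues in the completed $H^1$ of modular curves of a fixed tame level. If its Galois representation is absolutely irreducible at $p$, then its eigenspace is a finite direct sum of copies of one absolutely irreducible, non-ordinary, admissible unitary Banach representation of $\mathrm{GL}_2(\mathbb Q_p)$.*
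2. (Colmez, Dospinescu and Paškūnas [6].) *Let $\Pi$ be such a Banach representation, with trivial central character. After enlarging $E$, its semisimplified reduction is either irreducible and supersingular, or contained in $(I(\chi)\oplus I(\omega\chi^{-1}))^{\rm ss}$ for some $\chi$. In the second case it contains both infinite-dimensional constituents.*

Part 1 needs no hypothesis on the residual representation. It rests on [18] and, for $p=3$, on [19]. The last sentence of part 2 holds because Colmez's exact functor sends $\Pi$ to a representation of dimension two, kills characters, and sends each infinite-dimensional constituent to a character.

Assume now that $f$ is Eisenstein at $p$. Its residual characters are powers of the cyclotomic character, with exponents of sum $k-1$. Hence $\ell^{1-k/2}a_\ell\equiv\ell^j+\ell^{1-j}$ for a unique even $j$. Put
$$L_f=\Pi_f\cap\mathcal H(\mathcal O),\qquad\pi=L_f/\varpi L_f\subset\mathcal H(\mathbb F)_j .$$

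**Proposition 1.7.** *The only irreducible subrepresentation of $\pi$ is $\mathcal B_j$. The semisimplification of $\pi$ is contained in $(I(\omega^j)\oplus I(\omega^{1-j}))^{\rm ss}$ and contains both infinite-dimensional constituents.*

*Proof.* A nonzero subrepresentation has a nonzero $I_1$-fixed vector, so it contains $\mathcal B_j$ by Lemma 1.5.

The kernel of the map from $\mathcal H(E)$ to completed $H^1$ consists of boundary symbols, whose systems of eigenvalues are reducible. So $\Pi_f$ injects, and by admissibility its image is closed. By Lemma 1.4 and Theorem 1.6(1), $\Pi_f\simeq\Pi^{\oplus d}$ with $\Pi$ as in that theorem. Proposition 1.3 forces $d=1$. Now apply Theorem 1.6(2). Since $\mathcal B_j$ occurs, we are in the second case, with $\{\chi,\omega\chi^{-1}\}=\{\omega^j,\omega^{1-j}\}$. ∎

## 2. Cohomology of the normalizer of the torus

### 2.1. Definition and first computations

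Put $\mu=t(\mu_{p-1})$. Let $N\subset G$ be the subgroup generated by $\mu$, $t(1+p)$, $t(p)$ and $w$, regarded as a discrete group. Thus
$$N=(\mu\times\mathbb Z^2)\rtimes\langle w\rangle,$$
with $w$ acting by inversion. The subgroup $\mathbb Z^2$ has index prime to $p$. So for an $\mathcal O[N]$-module $X$,
$$H^i(N,X)=H^i(\mathbb Z^2,X^\mu)^{w}.$$
This vanishes for $i>2$. Since $w$ preserves the orientation of $\mathbb Z^2$, the group $H^2(N,X)$ is the module of coinvariants $X_N$.

Let $X$ be a $G$-stable submodule of $\mathcal H(\mathcal O)$ or $\mathcal H(\mathbb F)$. By Lemma 1.2, the formula $c\mapsto\Lambda_D(c(t(p)))$ on cocycles defines a linear form on $H^1(N,X)$. We denote it again by $\Lambda_D$.

**Lemma 2.1.** *Every $\Phi\in X^{T^\circ}$ defines a class $[\Phi]\in H^1(N,X)$ such that $\Lambda_D([\Phi])=\Lambda_D(\Phi)$ for all $D\in\mathcal D$.*

*Proof.* The group $N/(N\cap T^\circ)$ acts on $X^{T^\circ}$. It is the free product of the groups of order two generated by $w$ and $w'=t(p)w$. So there is a cocycle with $c(w)=0$ and $c(w')=\frac12(\Phi-w'\Phi)$. Then $c(t(p))=c(w'w)=c(w')$, and Lemma 1.2 gives the result. ∎

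For an $\mathbb F[N]$-module $X$, write $h(X)$ for the triple of dimensions of $H^0$, $H^1$ and $H^2$.

**Lemma 2.2.**

1. *The triple $h(I(\omega^i))$ is $(0,1,0)$ if $i$ is odd, $(0,0,0)$ if $i$ is even and $\omega^i\ne1$, and $(1,2,1)$ if $\omega^i=1$.*
2. *For $\eta=\omega^{(p-1)/2}$, we have $h(\eta\circ\det)=(0,0,0)$ and $h(\mathrm{St}\otimes\eta)=h(I(\eta))$.*
3. *We have $\mathrm{St}_N=0$.*
4. *If $X$ is a constituent of $I(\omega^i)$ and $\omega^i\ne1$, then $t(1+p)-1$ is surjective on $X^\mu$.*

*Proof.* Put $\chi=\omega^i$. Evaluation at $1$ and at $w$ gives an exact sequence of $N$-modules
$$0\to C_c^\infty(\mathbb Q_p^\times)\to I(\chi)\to\mathrm{Ind}_{\mu\times\mathbb Z^2}^N\chi\to0 .$$
Here an element $\varphi$ of the kernel is identified with $\psi(a)=\varphi(g_0t(a))$, where $g_0=\left(\begin{smallmatrix}1&0\\1&1\end{smallmatrix}\right)$. The torus acts on $\psi$ by translation. Since $g_0w=\left(\begin{smallmatrix}-1&1\\0&1\end{smallmatrix}\right)g_0$, we have $(w\psi)(a)=\chi(-1)\psi(1/a)$.

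In characteristic $p$, the difference operator on the locally constant functions on $\mathbb Z_p$ is surjective, and its kernel consists of the constants. So $t(1+p)-1$ is surjective on $C_c^\infty(\mathbb Q_p^\times)^\mu$, with kernel the finitely supported functions of the valuation. On that kernel $t(p)-1$ is injective, with cokernel spanned by $\mathbf 1_{\mathbb Z_p^\times}$.

Thus $C_c^\infty(\mathbb Q_p^\times)$ has cohomology for $\mu\times\mathbb Z^2$ only in degree one, where it is a line. As $w$ inverts $t(p)$, it acts on this line by $-\chi(-1)$. The induced module has no cohomology if $\chi\neq1$, and has dimensions $(1,2,1)$ if $\chi=1$. This proves (1).

Assertion (2) holds because $\eta\circ\det$ has no $\mu$-invariants. For (3), the $N$-invariant linear forms on $I(1)$ are the multiples of $\varphi(1)+\varphi(w)$, and this form does not kill the constants. Finally, if $\chi\ne1$ then $I(\chi)^\mu=C_c^\infty(\mathbb Q_p^\times)^\mu$. Each constituent is a quotient of $I(\chi)$ or has no $\mu$-invariants, which gives (4). ∎

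The next two subsections prove the following statement.

**Proposition 2.3.** *We have $h(\pi)=(0,1,0)$, and there is $\Phi\in\pi^{T^\circ}$ with $\Lambda_1(\Phi)\ne0$.*

### 2.2. The case $j=0$

This is the only case when $p=3$. The vector is a boundary symbol. If $\varphi\in I(1)$ is the characteristic function of $PI_1$, then $\partial\varphi\in\mathcal B_0\subset\pi$ is fixed by $T^\circ$, and
$$\Lambda_1(\partial\varphi)=\varphi(1)-\varphi(w)=1.$$

To compute $h(\pi)$ we use Hida's lowering of the level. On $U^\circ$-invariants, put $U_p=\sum_{b=0}^{p-1}u(b)t(p)$. This operator commutes with $T^\circ$.

**Lemma 2.4.** *Every odd vector $x\in\pi^{U^\circ}$ is killed by a power of $U_p$.*

*Proof.* For $1\le r\le s$, let $J(r,s)$ be the group generated by $U^\circ$, $t(1+p^r\mathbb Z_p)$ and $wu(p^s\mathbb Z_p)w$. The operator $U_p$ preserves $\pi^{J(r,s)}$, and sends it into $\pi^{J(r,s-1)}$ when $s>r$.

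Choose $r$ such that $x$ lies in the odd part $X$ of the finite-dimensional space $\pi^{J(r,r)}$. If no power of $U_p$ kills $x$, then $X'=\bigcap_m U_p^mX$ is nonzero and $U_p$ is bijective on it. The subspace $X''\subset X'$ fixed by the pro-$p$ group $t(1+p\mathbb Z_p)$ is then nonzero, and
$$X''=U_p^{r-1}X''\subset\pi^{J(1,1)}=\pi^{I_1}.$$
This contradicts Lemma 1.5(1). ∎

**Lemma 2.5.** *The trivial representation is a constituent of $\pi$, and $\pi_N=0$.*

*Proof.* Choose a composition series $0=\pi_0\subset\pi_1\subset\cdots\subset\pi$. Some quotient $\pi_s/\pi_{s-1}$ is the infinite-dimensional constituent of $I(\omega)$. The other quotients occur at most once each. They are among $\mathrm{St}$, the trivial representation and, if $p=3$, $\omega\circ\det$.

The function in $I(\omega)$ supported on $PwU^\circ$ and equal to $1$ on $wU^\circ$ is odd, and is fixed by $U^\circ$ and by $U_p$. Its image $x_0$ in $\pi_s/\pi_{s-1}$ is nonzero. By Lemma 2.4, $x_0$ has no odd $U^\circ$-fixed lift to $\pi_s$.

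Suppose that one of the two assertions fails. We construct such a lift one step at a time. Assume it has been found in $\pi_s/\pi_i$, with $1\le i<s$, and take an odd lift $x$ of it to $\pi_s/\pi_{i-1}$. Then $e=(u(1)-1)x$ lies in $\pi_i/\pi_{i-1}$. By smoothness, it suffices to arrange that $e=0$.

*If $\pi_i/\pi_{i-1}=\mathrm{St}$.* The operator $u(1)-1$ is surjective on $\mathrm{St}\simeq C_c^\infty(\mathbb Q_p)$. So we can correct $x$ and take the odd part again.

*If $\pi_i/\pi_{i-1}=\omega\circ\det$.* Here $u(b)x=x+be$ for $b\in\mathbb Z$. Applying $t(-1)$ gives $u(-b)x=x+be$. Hence $e=0$.

*If $\pi_i/\pi_{i-1}$ is trivial.* The first assertion then holds, so by assumption there is a nonzero $N$-invariant linear form $\nu$ on $\pi$. By Lemma 2.2, no other constituent carries such a form. So $\nu$ vanishes on $\pi_{i-1}$ and is injective on $\pi_i/\pi_{i-1}$. By smoothness, $\nu$ is invariant under $T^\circ$.

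Choose $r$ such that $t(1+p^r)$ fixes $x$, and put $y=u(1)t(p^r)x$. Then
$$t(1+p^r)y=u(1+p^r)t(p^r)x=u(1)t(p^r)u(1)x=y+e .$$
Thus $\nu(e)=0$, and $e=0$.

We reach an odd $U^\circ$-fixed lift of $x_0$ to $\pi_s$, a contradiction. ∎

A smooth vector fixed by $t(p)$ is fixed by both unipotent subgroups, so it generates a finite-dimensional representation. By Proposition 1.7, it follows that $H^0(N,\pi)=0$. Lemma 2.5 gives $H^2(N,\pi)=0$ and shows that both constituents of $I(1)$ occur in $\pi$. By Lemma 2.2, the Euler characteristic of $\pi$ is then $(1-2+1)-1=-1$. Hence $h(\pi)=(0,1,0)$.

### 2.3. The case $j\neq0$

Here $p\ge5$, and we take $2\le j\le p-3$. The equality $h(\pi)=(0,1,0)$ follows at once from Proposition 1.7 and Lemma 2.2. It remains to find the vector.

Let $\sigma$ and $\pi'$ be the kernel and the image of $\pi\to\mathcal Y_j$. By (1), the constituents of $\sigma$ are even, so they are constituents of $I(\omega^j)$. In particular $\pi'\neq0$.

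**Lemma 2.6.** *We have $\mathcal Y_j^{I_1}\subset\pi'$.*

*Proof.* Take an irreducible subrepresentation of $\pi'$. Its $I_1$-invariants are odd by Lemma 1.5(2), so it is a constituent of $I(\omega^{1-j})$. These invariants have dimension $2$ if $\omega^{2(1-j)}\neq1$, and dimension $1$ otherwise. By the same lemma they fill $\mathcal Y_j^{I_1}$. ∎

Let $\theta$ be the Teichmüller lift of $\omega^{j-1}$. Consider the Eisenstein series $F_\theta$ and the class $e_\theta\in\mathcal Y_j$ of Proposition A.1. This class lies in the $K$-span of $\mathcal Y_j^{I_1}$, hence in $\pi'$, and it is fixed by $T^\circ$.

Lift $e_\theta$ to $\pi^\mu$. By Lemma 2.2(4) and dévissage, $t(1+p)-1$ is surjective on $\sigma^\mu$. We can therefore correct the lift to a vector $\Phi\in\pi^{T^\circ}$.

**Lemma 2.7.** *We have $\Lambda_1(\Phi)=(B_j/j)^2$ in $\mathbb F$, where $B_j$ is the Bernoulli number.*

*Proof.* Put $\phi=\Phi(\cdot,1)$. Choose $r\geq2$ so large that $\Phi$ is fixed by the principal congruence subgroup $K(p^r)$, and that
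$$\phi(\{0,\gamma0\})\equiv\int_0^{\gamma0}F_\theta(z)\,dz\tag{3}$$
for all $\gamma\in\Gamma(p^r)$. The integral converges because $F_\theta$ vanishes at the cusp $0$.

Let $\Gamma'\subset\mathrm{SL}_2(\mathbb Z)$ be the group of matrices congruent modulo $p^r$ to $\mathrm{diag}(\zeta^{-1},\zeta)$ for some $\zeta\in\mu_{p-1}$. Both $\phi$ and $F_\theta(z)dz$ are invariant under $\Gamma'$, so both sides of (3) are homomorphisms on $\Gamma'$. Since $\gamma^{p-1}\in\Gamma(p^r)$ for $\gamma\in\Gamma'$, the integral is $p$-integral and (3) holds on all of $\Gamma'$.

Choose a prime $\ell$ congruent modulo $p^r$ to a generator of $\mu_{p-1}$, and let $b$ run through $0,p^r,\dots,(\ell-1)p^r$. Then $m_{b,\ell}\in T^\circ K(p^r)$, and each $b/\ell$ lies in the $\Gamma'$-orbit of $0$. Evaluating $T_\ell\Phi=(\ell^j+\ell^{1-j})\Phi$ at $(\{0,\infty\},1)$ gives Manin's identity
$$(1+\ell-\ell^j-\ell^{1-j})\,\phi(\{0,\infty\})=\sum_b\phi(\{0,b/\ell\}).$$
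Integrating the Hecke relation for $F_\theta$ gives in the same way
$$(1+\ell-\ell\theta(\ell)-\bar\theta(\ell))\int_0^{i\infty}F_\theta\,dz=\sum_b\int_0^{b/\ell}F_\theta\,dz .$$
The right sides are congruent by (3). Both factors on the left reduce to $(1-\ell^j)(1-\ell^{1-j})\neq0$. Thus $\Lambda_1(\Phi)$ is the reduction of $\int_0^{i\infty}F_\theta\,dz$, which Proposition A.1 computes. ∎

Since $p$ is regular, Kummer's criterion shows that $B_j$ is a $p$-adic unit. This completes the proof of Proposition 2.3.

### 2.4. Central values

**Theorem 2.8.** *The map $\Lambda_1:H^1(N,L_f)\to\mathcal O$ is an isomorphism.*

*Proof.* Since $\mathbb Z^2$ has index prime to $p$ in $N$, the trivial module has a resolution of length two by finitely generated projective $\mathcal O[N]$-modules. So $H^*(N,L_f)$ is computed by a complex $C^0\to C^1\to C^2$ of torsion-free, $\varpi$-adically complete modules. The reduction of this complex computes $H^*(N,\pi)$.

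By Proposition 2.3, the map $C^1\to C^2$ is surjective modulo $\varpi$, hence surjective. Its kernel $Z$ is therefore complete, and $Z/\varpi Z$ is the module of cocycles of the reduced complex. Choose $z\in Z$ lifting a generator of $H^1(N,\pi)$. As $h(\pi)=(0,1,0)$, the map $C^0\oplus\mathcal Oz\to Z$ is bijective modulo $\varpi$, hence bijective. Thus $H^1(N,L_f)$ is free on $z$.

By Proposition 2.3 and Lemma 2.1, $\Lambda_1$ is nonzero on $H^1(N,\pi)$. So $\Lambda_1(z)$ is a unit. ∎

The last ingredient is the following.

**Theorem 2.9** (Waldspurger [24]; Friedberg and Hoffstein [10]). *Let $f$ be a newform with trivial character and root number $+1$, and let $S$ be a finite set of places of $\mathbb Q$. There is a quadratic character $\chi$, trivial at the places of $S$, with $L(f\otimes\chi,k/2)\ne0$.*

*Proof of the main theorem.* If the root number is $-1$, the central value vanishes by the functional equation. Suppose that it is $+1$, and scale $\Phi_f$ so that it lies in $L_f$.

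Theorem 2.9 with $S=\{p,\infty\}$ and Proposition 1.3 give $D\in\mathcal D$ with $\Lambda_D(\Phi_f)\ne0$. By Lemma 2.1, the class $[\Phi_f]\in H^1(N,L_f)$ is nonzero. By Theorem 2.8,
$$\Lambda_1(\Phi_f)=\Lambda_1([\Phi_f])\neq0 .$$
By Proposition 1.3, this means that $L(f,k/2)\ne0$. ∎

*Proof of the corollary.* The primes $3$, $5$ and $7$ are regular, and for them $X_1(p)$ has genus zero. The proof of Lemma 1.5(1) then shows that $\mathcal H(\mathbb F)^{I_1}\subset\bigoplus_j\mathcal B_j$.

For any newform $f$ on $\Gamma_0(p^n)$, the reduction of $\Pi_f\cap\mathcal H(\mathcal O)$ has a nonzero $I_1$-fixed vector. So its system of eigenvalues has the form (2), and $f$ is Eisenstein at $p$. The theorem applies.

In weight two, the root number is the opposite of the Fricke eigenvalue. The assertion on $J_0(p^n)$ thus follows from the theorem of Kolyvagin and Logachev [13]: the abelian variety attached to $f$ has finite Mordell–Weil group if $L(f,1)\neq0$. ∎

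**Remark 2.10.** The proof also gives a divisibility. If $f$ is as in the theorem and has root number $+1$, then
$$\sqrt D\,L(f\otimes\chi_D,k/2)/L(f,k/2)\in\mathcal O\qquad\text{for all }D\in\mathcal D .$$
It gives no information on $L'(f,k/2)$ when the root number is $-1$.

## Appendix A. Classical computations on Siegel units

Evaluating cocycles at $g=1$ gives a map
$$\mathrm{res}:\mathcal Y\to\mathcal Y^\circ=\varinjlim_r\mathrm{Hom}(\Gamma(p^r),\mathbb F).$$
We normalize its sign so that the class of $\Phi\in\mathcal H(\mathbb F)$ maps to $\gamma\mapsto\Phi(\{0,\gamma0\},1)$.

We have $\mathcal Y=H^1(\mathrm{PGL}_2(\mathbb Z),C(K))$, and $\Gamma(p^r)$ has index at most two in $\mathrm{PGL}_2(\mathbb Z)\cap K(p^r)$. So by Shapiro's lemma and Frobenius reciprocity, $\mathrm{res}$ induces
$$\mathrm{Hom}_K(\mathcal W,\mathcal Y)=\mathrm{Hom}_{\mathrm{PGL}_2(\mathbb Z)}(\mathcal W,\mathcal Y^\circ)\tag{4}$$
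for every smooth representation $\mathcal W$ of $K$. The same holds for the torsion-free module $\mathcal Y_{\mathbb Z_p}$ defined with locally constant $\mathbb Z_p$-valued functions.

Let $p\geq5$, and let $j$ be even with $2\le j\le p-3$. Let $\theta$ be the Teichmüller lift of $\omega^{j-1}$, an odd Dirichlet character, and $\tau(\theta)$ its Gauss sum. With $q^x=e^{2\pi ixz}$, put
$$F_\theta(z)=-\frac{2\tau(\theta)}p\sum_{m,d\geq1}\bar\theta(m)\,\theta(d)\,d\;q^{md/p}.$$

**Proposition A.1.**

1. *The series $F_\theta$ is modular of weight $2$ for the matrices of $\mathrm{SL}_2(\mathbb Z)$ that are diagonal modulo $p$. It vanishes at $0$ and $\infty$, and its Hecke eigenvalues are $\bar\theta(\ell)+\ell\theta(\ell)$.*
2. *Its periods on $\Gamma(p^2)$ are $p$-integral. Their reduction is $\mathrm{res}(e_\theta)$ for a $T^\circ$-fixed class $e_\theta$ in the $K$-span of $\mathcal Y_j^{I_1}$.*
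3. *We have $\int_0^{i\infty}F_\theta(z)\,dz=B_{1,\theta}^2\equiv(B_j/j)^2\pmod p$.*

*Proof.* For $x=(a,b)\in\mathbb F_p^2\smallsetminus\{0\}$, with $0\le a<p$ and $\zeta_p=e^{2\pi i/p}$, consider the Siegel unit
$$g_x=q^{B_2(a/p)/2}\prod_{m\ge0}(1-q^{m+a/p}\zeta_p^{b})\prod_{m\ge1}(1-q^{m-a/p}\zeta_p^{-b}).$$
By [14, Chapter 2], it has no zero and is invariant under $\Gamma(12p^2)$. For $\gamma\in\mathrm{SL}_2(\mathbb Z)$, the function $g_x\circ\gamma$ is a constant multiple of $g_{x\gamma}$. Moreover $g_{(a,b)}(-\bar z)=\overline{g_{(a,-b)}(z)}$.

(1) Expanding the logarithms gives
$$F_\theta\,dz=\frac1{2\pi i}\sum_{a,b}\theta(a)\theta(b)\,d\log g_{(a,b)}.$$
This proves modularity. It also shows that $z\mapsto-1/z$ preserves $F_\theta\,dz$ up to sign, so the vanishing at $\infty$ implies the vanishing at $0$. The eigenvalues are read off the $q$-expansion.

(2) The periods of $\frac1{2\pi i}d\log g_x$ on $\Gamma(12p^2)$ are integers. The index of this group in $\Gamma(p^2)$ is prime to $p$, so the periods define $[g_x]\in\mathrm{Hom}(\Gamma(p^2),\mathbb Z_p)$.

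Let $\mathcal W$ be the module of functions $\psi:\mathbb F_p^2\smallsetminus\{0\}\to\mathbb Z_p$ with $\psi(cx)=\theta(c)^2\psi(x)$. The group $K$ acts on it by $(\kappa\psi)(x)=\theta(\det\kappa)^{-1}\psi(x\kappa)$. The map
$$\psi\mapsto\sum_x\psi(x)[g_x]$$
is equivariant for $\mathrm{SL}_2(\mathbb Z)$. It is also equivariant for $t(-1)$, because complex conjugation reverses winding numbers and $\theta(-1)=-1$. By (4), it comes from a $K$-map $S:\mathcal W\to\mathcal Y_{\mathbb Z_p}$.

The function $\psi_0(a,b)=\theta(a)\theta(b)$ is fixed by $T^\circ$, and $\mathrm{res}\,S(\psi_0)$ is the period homomorphism of $F_\theta$. Since $\mathrm{PGL}_2(\mathbb Z)T^\circ$ is dense in $K$, the map $\mathrm{res}$ is injective on $T^\circ$-fixed classes. On such classes it carries $T_\ell$ to the classical operator. So $S(\psi_0)$ has the eigenvalues of (1), which reduce to $\ell^{1-j}+\ell^j$.

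The representation $\mathcal W\otimes\mathbb Q_p$ of $\mathrm{PGL}_2(\mathbb F_p)$ is irreducible unless $\theta^2=1$. In that case it is irreducible modulo the constants, and $S$ kills these because $\prod_xg_x$ is constant. So all of $S(\mathcal W)$ has the same eigenvalues.

Finally, $\mathcal W$ is generated under $K$ by an $I_1$-fixed function supported on a line. We take for $e_\theta$ the reduction of $S(\psi_0)$.

(3) This is an instance of the formula for the periods of Eisenstein series in terms of Bernoulli distributions ([22]; see also [3]). Directly, the Mellin transform gives
$$\int_0^{i\infty}F_\theta\,dz=-\frac{i\,\tau(\theta)}\pi\,L(0,\theta)\,L(1,\bar\theta).$$
Now $L(0,\theta)=-B_{1,\theta}$, $L(1,\bar\theta)=\pi i\,\tau(\bar\theta)B_{1,\theta}/p$ and $\tau(\theta)\tau(\bar\theta)=-p$. So the integral equals $B_{1,\theta}^2$. The congruence $B_{1,\theta}\equiv B_j/j$ is [25, Corollary 5.15]. ∎

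## References

1. O. Balkanova and D. Frolenkov, *Non-vanishing of automorphic L-functions of prime power level*, Monatsh. Math. 185 (2018).
2. L. Barthel and R. Livné, *Irreducible modular representations of GL₂ of a local field*, Duke Math. J. 75 (1994).
3. D. Bernardi and B. Perrin-Riou, *Symboles modulaires et produit de Petersson*, arXiv (2020).
4. A. Brumer, *The rank of J₀(N)*, Astérisque 228 (1995).
5. A. Burungale, S. Kobayashi, K. Nakamura and K. Ota, *A local sign decomposition for symplectic self-dual Galois representations of rank two*, arXiv:2508.17776.
6. P. Colmez, G. Dospinescu and V. Paškūnas, *The p-adic local Langlands correspondence for GL₂(ℚₚ)*, Camb. J. Math. 2 (2014).
7. P. Colmez and S. Wang, *Une factorisation de la cohomologie complétée et du système de Beilinson–Kato*, arXiv:2104.09200.
8. M. Emerton, *p-adic L-functions and unitary completions of representations of p-adic reductive groups*, Duke Math. J. 130 (2005).
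9. M. Emerton, *On the interpolation of systems of eigenvalues attached to automorphic Hecke eigenforms*, Invent. Math. 164 (2006).
10. S. Friedberg and J. Hoffstein, *Nonvanishing theorems for automorphic L-functions on GL(2)*, Ann. of Math. 142 (1995).
11. H. Iwaniec and P. Sarnak, *The non-vanishing of central values of automorphic L-functions and Landau–Siegel zeros*, Israel J. Math. 120 (2000).
12. S. Jin, *Zagier's central period conjecture and determination of eigenforms by fixed quadratic twists*, arXiv:2612.28377.
13. V. Kolyvagin and D. Logachev, *Finiteness of the Shafarevich–Tate group and the group of rational points for some modular abelian varieties*, Leningrad Math. J. 1 (1990).
14. D. Kubert and S. Lang, *Modular units*, Springer, 1981.
15. Yu. Manin, *Parabolic points and zeta functions of modular curves*, Izv. Akad. Nauk SSSR 36 (1972).
16. B. Mazur, *On the arithmetic of special values of L functions*, Invent. Math. 55 (1979).
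17. L. Pan, *On locally analytic vectors of the completed cohomology of modular curves*, Forum Math. Pi 10 (2022).
18. V. Paškūnas, *The image of Colmez's Montreal functor*, Publ. Math. IHÉS 118 (2013).
19. V. Paškūnas and S.-N. Tung, *Finiteness properties of the category of mod p representations of GL₂(ℚₚ)*, Forum Math. Sigma 9 (2021).
20. D. Rouymi, *Mollification et non annulation de fonctions L automorphes en niveau primaire*, J. Number Theory 132 (2012).
21. D. Savitt, *On a conjecture of Conrad, Diamond, and Taylor*, Duke Math. J. 128 (2005).
22. G. Stevens, *Arithmetic on modular curves*, Birkhäuser, 1982.
23. V. Vatsal, *Canonical periods and congruence formulae*, Duke Math. J. 98 (1999).
24. J.-L. Waldspurger, *Correspondances de Shimura et quaternions*, Forum Math. 3 (1991).
25. L. Washington, *Introduction to cyclotomic fields*, 2nd ed., Springer, 1997.
26. *Proportion of Hecke eigenforms with nonzero central L-values II*, arXiv:2612.44072.
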